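\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}

\title{Smith's Longest Cycles Conjecture to Within Two Vertices at Polylogarithmic Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smith conjectured that two longest cycles of a $k$-connected graph, $k\geq 2$, always have at least $k$ common vertices.
Ma, Ning, and Zhao proved the bound $k/600$, and Guti\'errez proved the conjecture for graphs of order $n$ with $k\geq (n+30)/9$.
We show that, for an absolute constant $A$, there are at least $k-2$ common vertices whenever $k\geq(\ln n)^A$, and at least $k$ whenever $k\geq \sqrt n\,(\ln n)^A$.
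The main tool is a quantitative form of P\'osa rotation.
\end{abstract}

\maketitle

\section{Introduction}
Two longest cycles of a $2$-connected graph meet in at least two vertices.
A conjecture recorded by Gr\"otschel \cite{Gr} in 1984 predicts how this fact extends to higher connectivity.

\begin{conjecture}[Smith]
If $k\geq 2$, then any two longest cycles of a $k$-connected graph have at least $k$ common vertices.
\end{conjecture}

The graph $K_{k,2k}$ shows that $k$ cannot be increased.

\subsection{Previous Results and Approaches}
The conjecture holds for $k\leq 8$ by work of Gr\"otschel \cite{Gr} and of Stewart and Thompson \cite{ST}.
For graphs of order $n$, Guti\'errez and Valqui \cite{GV} proved it when $k\geq (n+16)/7$, and Guti\'errez \cite{Gu} extended this to $k\geq(n+30)/9$.

For general $k$, the bound $\sqrt k-1$ of Burr and Zamfirescu (see \cite{CFG}) was raised to $\Omega(k^{3/5})$ by Chen, Faudree, and Gould \cite{CFG}, to $\Omega(k^{5/8})$ by Groenland, Longbrake, Steiner, Turcotte, and Yepremyan \cite{GLSTY}, to $\Omega(k^{2/3})$ by Ma and Zhao \cite{MZ}, and to $\Omega(k^{8/11})$ by D.~M.~Chen \cite{Ch}.
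These proofs bound the number of edges in an auxiliary graph that records disjoint paths between the two cycles.

Ma, Ning, and Zhao \cite{MNZ} obtained the first linear bound, $k/600$, in a different way.
They use a local version of a theorem of Bondy and Locke \cite{BL} to turn a long path outside a longest cycle into a long cycle, and then show that its attachments are far apart.
Both steps lose a constant factor.

\subsection{Our Contribution}
When the connectivity is at least polylogarithmic in the circumference, we replace the constant factor by an additive error of two.

\begin{theorem}\label{thm:main}
There is an absolute constant $A$ such that the following holds for all $k\geq2$.
If a $k$-connected graph has circumference $\ell$ and $k\geq(\ln \ell)^A$, then any two of its longest cycles have at least $k-2$ common vertices.
\end{theorem}

In a smaller range we obtain the conjecture itself.

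\begin{theorem}\label{thm:exact}
If moreover $k\geq\sqrt \ell\,(\ln\ell)^A$, then any two longest cycles have at least $k$ common vertices.
\end{theorem}

Since $\ell\leq n$, Theorem \ref{thm:exact} lowers the connectivity at which the conjecture is known from linear in $n$ to $n^{1/2+o(1)}$.
Adding a universal vertex, as in \cite{GV}, transfers both theorems to longest paths, with $\ell$ replaced by $n+1$.
In particular, Hippchen's conjecture that two longest paths share $k$ vertices holds in the corresponding range.
We do not settle Smith's conjecture in general: our argument gives nothing when $\ell>\exp(k^{1/A})$, and we cannot recover the last two vertices in Theorem \ref{thm:main}.

As in \cite{MNZ}, we compare paths outside a longest cycle with the spacing of their attachments.
To avoid losing a constant factor, we move the end of a path by the rotations of P\'osa \cite{Po}, allowing the path to shrink, and show that $N$ disjoint routes to a target let us reach it while losing only an $O(\ln \ell/N)$ fraction of the path.
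From this we deduce that a counterexample resembles the extremal example: almost all fragments of the two cycles have almost the same length, and each can be attached to almost every common vertex.
Connectivity then produces a path that is too long for this structure.

\subsection{Roadmap}
Section \ref{sec:prelim} fixes notation and proves the rotation lemma with two of its consequences.
Section \ref{sec:proof} states and proves the structure theorem, and then derives Theorems \ref{thm:main} and \ref{thm:exact}.

\section{Preliminaries and Conventions}\label{sec:prelim}
Let $G$ be $k$-connected, let $X$ and $Y$ be longest cycles of $G$, of length $\ell$, and put $M=V(X)\cap V(Y)$ and $m=|M|\geq2$.
We assume throughout that $m<k$ and $k\geq(\ln\ell)^A$.
Then $G$ is not Hamiltonian, so $\ell\geq 2k$ by Dirac's theorem \cite{Di}.
Set
\[
L=\ln\ell,\qquad \mu=\frac{\ell}{k}\geq2,\qquad \lambda=20L\mu,\qquad \eps=L^{-10},\qquad \eta=10^{-4},\qquad \Delta=\Big\lfloor\frac{3L\lambda}{\eps k}\Big\rfloor .
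\]
By taking $A$ large, we may assume that $L$ is large and that $k$ exceeds every fixed power of $L$ that appears below.
In particular, $\Delta\leq\eps\mu$.
All implied constants are absolute and independent of $A$.

\subsection{Fragments, Ears, and Fans}
We write $|P|$ for the number of vertices of a path $P$, and call $\|P\|=|P|+1$ its \emph{span}.
\emph{Length} always counts edges.
An \emph{arc} of a cycle $C$ is a subpath of $C$.
An \emph{ear} of $C$ is a path that meets $C$ exactly in its two distinct ends.
An ear of a longest cycle is no longer than either arc between its ends.

For $C\in\{X,Y\}$, the set $M$ divides $C$ into $m$ arcs, called \emph{$C$-segments}.
Following \cite{Ch}, we call their interiors \emph{$C$-fragments}, but we allow a fragment to be empty.
The two ends of a segment are the \emph{anchors} of its fragment.
The span of a fragment is the length of its segment, so the spans of the $C$-fragments sum to $\ell$.
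Any vertex $z$ of a fragment $\sigma$ determines two subpaths from $z$ to the ends of $\sigma$, and the \emph{longer part} has at least $\|\sigma\|/2$ vertices.
We use the same term for other paths.

A \emph{fan} from $y$ to a set $T\not\ni y$ is a family of paths from $y$ to $T$ that share only $y$ and meet $T$ only in their last vertices, the \emph{ends} of the fan.
It is \emph{inside} a set $K$ if all its other vertices lie in $K$.
By Menger's theorem, there is a fan of $k$ paths whenever $|T|\geq k$.
We also need the following result \cite{BL}.

\begin{theorem}[Bondy and Locke]\label{thm:BL}
A $3$-connected graph with a path of length $p$ has a cycle of length at least $2p/5$.
\end{theorem}

\subsection{Moving the End of a Path}
The counting in the next proof borrows the ``elder rule'' from persistent homology \cite{EH}.

\begin{lemma}\label{lem:rot}
In any graph, let $P$ be a path from $b$ to $y$ with $p\leq3\ell$ vertices, let $I$ be a subpath containing $y$, and let $T$ be a vertex set disjoint from $P$.
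Let $\mathcal W$ be a family of $N$ paths from $I$ to $T$ that are pairwise disjoint outside $I\cup T$.
Then $P\cup\bigcup\mathcal W$ contains a path from $b$ to $T$ that meets $T$ only in its last vertex and misses at most $|I|-1+3Lp/N$ vertices of $P$.
\end{lemma}

\begin{proof}
We may assume that each path of $\mathcal W$ meets $T$ only in its last vertex.
Cut these paths at the vertices of $P$.
Call the pieces that end in $T$ \emph{outlets}, and call the other pieces, apart from edges of $P$, \emph{chords}.
The interiors of the chords and outlets are disjoint from each other and from $P$.

Starting from $Q=P$, we apply two kinds of moves to a path $Q$ from $b$ to an \emph{endpoint} $x\in V(P)$.
\begin{itemize}
\item If the last edge of $Q$ belongs to $P$, we may \emph{shrink} $Q$ by deleting $x$.
\item If a chord not in $Q$ joins $x$ to $w\in V(Q)$, and the edge $ww'$ that follows $w$ on $Q$ belongs to $P$, we may \emph{rotate} at the \emph{pivot} $w$ by adding the chord and deleting $ww'$.
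\end{itemize}
Each move loses at most one vertex of $P$.
It deletes exactly one edge of $P$, and this edge is incident with the new endpoint.
Let $S_t$ be the set of endpoints obtainable in at most $t$ moves.
Call the components of $P[S_t]$ \emph{runs}, and let $c_t$ be their number.
Let $t^*$ be the least $t$ for which $S_t$ contains the first vertex of an outlet.
Shrinking alone shows that $t^*\leq p-1$ and $V(I)\subseteq S_{|I|-1}$.
It suffices to prove that $t^*\leq |I|-1+3Lp/N$.

Let $|I|-1\leq t<t^*$.
Each path of $\mathcal W$ contains an edge of $P$ or a chord that leads from some $x\in S_t$ to some $w\in V(P)\setminus S_t$, and these $N$ vertices $w$ are distinct.
If $w$ has no neighbor on $P$ in $S_t$, then $x$ and $w$ are joined by a chord, and all edges of $P$ at $w$ survive in a path that reaches the endpoint $x$ within $t$ moves.
So we may rotate that path at $w$.
In either case $w$ has a neighbor on $P$ in $S_{t+1}$.
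Hence $N\leq|S_{t+1}\setminus S_t|+2c_{t+1}$, and summing over $t$ gives
\begin{equation}\label{eq:sum}
N(t^*-|I|+1)\leq p+2\sum_{t\leq t^*}c_t .
\end{equation}

Let $s(v)$ be the least $t$ with $v\in S_t$.
Order these vertices by $s(v)$, breaking ties in a fixed way, and call the first vertex of a run its \emph{elder}.
Say that $v$ \emph{reaches age $a$} if $s(v)+a\leq t^*$ and $v$ is the elder of its run in $S_{s(v)+a}$.
We claim that $v$ is then an end of a subpath $P_v$ of $P$ that has $a+1$ vertices and lies in $S_{s(v)+a}$.

Put $s=s(v)$, and let $Q$ be a path with endpoint $v$ obtained in $s$ moves.
It contains at least $p-s\geq a+1$ vertices of $P$.
Let $v=v_0,\dots,v_j$ be the maximal final subpath of $Q$ that consists of edges of $P$.
Shrinking shows that $v_i\in S_{s+i}$, so we are done if $j\geq a$.
Otherwise $v_j\neq b$, so $v_j$ is an end of a chord in $Q$.
Thus $v_j$ was an earlier endpoint or a pivot.
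It was not the pivot of the last move, since that move would have deleted the edge $v_jv$ of $P$, whereas $v_0,\dots,v_j$ is a subpath of both $P$ and $Q$.
Therefore $v_j$ or one of its neighbors on $P$ lies in $S_{s-1}$.
Then the run of $v$ in $S_{s+a}$ contains a vertex that precedes $v$, a contradiction.
This proves the claim.

If $v$ precedes $v'$ and both reach age $a$, then $P_v$ and $P_{v'}$ are disjoint, since otherwise $v$ would lie in the run of $v'$ in $S_{s(v')+a}$.
So at most $p/(a+1)$ vertices reach age $a$.
Counting runs by their elders gives $\sum_{t\leq t^*}c_t\leq p(1+\ln p)$.
The right side of \eqref{eq:sum} is therefore at most $3Lp$.
\end{proof}

We will often use the following special case: if $|P|\leq\lambda$ and the paths form a fan from $y$ with at least $\eps k$ paths, then at most $\Delta$ vertices of $P$ are missed.

\begin{corollary}\label{cor:forest}
A linear forest in $G$ with at most $J\leq k/(9L)$ components has at most $\ell+9JL\mu$ vertices.
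In particular, every path disjoint from a longest cycle has span at most $\lambda$.
\end{corollary}

\begin{proof}
Use induction on $J$, and suppose that $F$ is a larger forest.
We may assume that it has at most $3\ell$ vertices.
Add at most $J-1$ new edges to turn $F$ into a path $P$ with ends $y$ and $z$, and let $b$ be the neighbor of $z$ on $P$.
Apply Lemma \ref{lem:rot} to $P-z$, with $I=\{y\}$, $T=\{z\}$, and $k$ internally disjoint paths of $G$ from $y$ to $z$.
Adding the edge $zb$ to the result gives a cycle with more than $\ell+9(J-1)L\mu$ vertices and at most $J-1$ new edges.
It cannot lie in $G$, and deleting its new edges contradicts the induction hypothesis.
For the last assertion, take $J=2$.
\end{proof}

\subsection{The Spread of Fans}
The fans from the vertices of a path cannot all end in a small part of a longest cycle.

\begin{lemma}\label{lem:spread}
Let $C$ be a longest cycle, let $Q$ be a path in $G-C$ with $h$ vertices, and let $\Pi\subseteq V(C)$ be a union of $r$ arcs.
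For each $y\in V(Q)$, let $\Phi_y$ be a possibly empty fan from $y$ to $C$.
Then the average over $y$ of the number of ends of $\Phi_y$ in $\Pi$ is $O\big(L^2(r+|\Pi|/h)\big)$.
\end{lemma}

\begin{proof}
Number the vertices of $C$ consecutively and divide them dyadically into \emph{cells}, those of level $j$ having at most $2^j$ vertices.
The top level $j^*$ satisfies $h/2<2^{j^*}\leq h$.
Call a cell \emph{rich} for $y$ if it contains at least $40L$ ends of $\Phi_y$.

Suppose that a cell of level $j$ is rich for two vertices $y,y'$ at distance at least $2^{j+1}$ on $Q$.
Apply Lemma \ref{lem:rot} to the subpath between them, first moving the end $y$ to a vertex $u$ of the cell, and then fixing $u$ and moving $y'$ to another vertex of the cell.
Each step misses at most a $1/13$ fraction of the current path.
We obtain an ear with more than $2^j$ inner vertices and both ends in the cell, which is impossible.
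So a cell of level $j$ is rich for at most $2^{j+1}$ vertices.

The set $\Pi$ meets $\nu=O(r+|\Pi|/h)$ top cells.
Within these, each of the $O(L)$ levels contributes at most $2\nu h$ pairs consisting of a vertex and a cell that is rich for it.
No cell of level $0$ is rich, so every end of $\Phi_y$ in $\Pi$ lies in a top cell that is not rich for $y$, or in a non-rich child of a rich cell.
The total number of these ends over all $y$ is therefore $O(L^2\nu h)$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:exact} via a Structure Theorem}\label{sec:proof}

\subsection{Setup}
Since $m<k$, the graph $G-M$ is connected.

\begin{definition}
For a nonempty fragment $\sigma$, let $B_\sigma$ be the vertex set of $\sigma$ together with those components of $G-X-Y$ whose neighbors outside $M$ all lie on $\sigma$.
An \emph{exit} of $\sigma$ is a vertex of $B_\sigma$ with a neighbor outside $B_\sigma\cup M$.
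\end{definition}

The sets $B_\sigma$ are connected and pairwise disjoint, and every exit of $\sigma$ lies on $\sigma$.
From each exit there is a \emph{link}, by which we mean a path to another fragment whose inner vertices avoid $X$, $Y$, and all the sets $B_\rho$.
Our goal is the following description of $G$.

\begin{theorem}\label{thm:structure}
There are a number $a\leq(1+\eta)\mu$ and a set $M_0\subseteq M$ with $|M_0|\geq(1-O(\eps))k$ for which the following hold.
Call a fragment \emph{regular} if both its anchors lie in $M_0$, and \emph{irregular} otherwise.
\begin{enumerate}[label=(\roman*)]
\item Every regular fragment $\sigma$ is nonempty and has span within $8\Delta$ of $a$.
Each subpath of $\sigma$ from an exit to an end has more than $0.489\mu+1$ vertices.
\item If $\sigma$ is regular, $z\in V(\sigma)$, and $u\in M$, then some path from $z$ to $M_0\setminus\{u\}$ has all its other vertices in $B_\sigma$, and at least $\|\sigma\|/2-\Delta$ of them.
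\item Let $C\in\{X,Y\}$, and let $E$ be a path between distinct vertices of $M_0$ whose interior avoids $M$.
If $E$ meets at most three regular fragments and no irregular $C$-fragment, then $E$ has length at most $a+152\Delta$.
\end{enumerate}
\end{theorem}

Below, $C$ denotes either of $X,Y$, and $C'$ denotes the other.
Put
\[
R_0=2\lceil L^{24}\rceil,\qquad J_0=\lceil L^{49}\rceil,\qquad R=2\lceil L^{61}\rceil .
\]

\subsection{Isolating Fragments}
We first find disjoint regions in which rotations can be carried out independently.

\begin{definition}
A \emph{chamber} of $C$ is a connected set $K\subseteq V(G-C)$ in which all but at most $\eps\mu$ vertices are \emph{free}, meaning that they have a fan to $C$ inside $K$ with at least $(1-\eps)k$ paths.
\end{definition}

\begin{lemma}\label{lem:chambers}
Among any $k/L^{12}$ or more nonempty $C'$-fragments, there are $2R$ that lie in pairwise disjoint chambers of $C$, each of which meets at most $\eps k$ $C'$-fragments.
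\end{lemma}

\begin{proof}
All fragments in this proof are $C'$-fragments, and all neighborhoods are taken in $G-C$.
Put $\gamma=L^{-90}$, $r=\lceil2/\gamma\rceil$, and $N=\lceil L^{13}\rceil$.
Divide each fragment into $O(L^{11})$ subpaths, called \emph{intervals}, with at most $q=\max\{1,\lfloor\eps\mu/10\rfloor\}$ vertices each.
A \emph{pocket} for an interval is a connected subset of $V(G-C)$ that contains it, has at most $rN$ neighbors, and meets at most $\gamma k$ fragments.
An interval with no pocket is \emph{heavy}.
A fragment is \emph{exceptional} if its heavy intervals cover more than $\eps\mu$ vertices.

Let $\mathcal E$ be a nonempty family of exceptional fragments.
We grow a path in $G-C$ that always ends with a heavy interval $I$, starting from one such interval in a member of $\mathcal E$.
Let $T$ be the union of the members not yet visited.
Suppose that $G-C$ has $N$ paths from $I$ to $T$ that are disjoint outside $I$.
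By Lemma \ref{lem:rot}, we can move the end of our path to a vertex $z$ of a new member, losing at most $q-1+3L\lambda/N\leq\eps\mu/5$ vertices.
On one side of $z$, counting $z$ itself, this member has more than $\eps\mu/2$ vertices in heavy intervals.
We continue on that side to the far end of the last heavy interval.
This interval is traversed completely, and the path grows by more than $\eps\mu/4$ vertices in total.
By Corollary \ref{cor:forest}, the process stops after $O(L^{11})$ steps.
Menger's theorem then gives a set $S$ of fewer than $N$ vertices, disjoint from $I$, that meets every path from $I$ to $T$ in $G-C$.
If $W$ is the component of $G-C-S$ containing $I$, then $W\cup S$ meets only $O(L^{13})$ members of $\mathcal E$.

Start with all exceptional fragments, apply this procedure, discard the members that meet $W\cup S$, and repeat.
Suppose that we complete $r$ rounds, obtaining intervals $I_j$ and sets $S_j$.
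Let $W_j$ be the component of $G-C-(S_1\cup\dots\cup S_j)$ containing $I_j$.
These sets are pairwise disjoint and have at most $rN$ neighbors each.
As $I_j$ is heavy, $W_j$ meets more than $\gamma k$ fragments, and so it contains more than $\gamma k-rN\geq\gamma k/2$ of them entirely.
This gives more than $k$ fragments, which is impossible.
Hence there are only $O(rL^{13})$ exceptional fragments.

For each other nonempty fragment $\sigma$, fix a pocket for each of its non-heavy intervals.
Let $W_\sigma$ be the union of $V(\sigma)$ and these pockets, and let $S_\sigma$ be the union of the neighborhoods of the pockets.
Then $|S_\sigma|=O(L^{114})$, and $W_\sigma\cup S_\sigma$ meets $O(k/L^{79})$ fragments.
A digraph with maximum outdegree $d$ has an independent set containing at least a $1/(2d+1)$ fraction of its vertices.
So we can choose $2R$ of the given fragments such that $W_\sigma\cup S_\sigma$ avoids $\tau$ for all distinct chosen $\sigma,\tau$.

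Let $K_\sigma$ be the component containing $\sigma$ of $G[W_\sigma]-\bigcup_{\tau\neq\sigma}S_\tau$, where $\tau$ ranges over the chosen fragments.
It avoids each such $\tau$, and it cannot enter a pocket of $\tau$ without meeting $S_\tau$.
So the sets $K_\sigma$ are disjoint.
All but at most $\eps\mu$ vertices $y\in K_\sigma$ lie in a pocket of $\sigma$.
From a fan of $k$ paths from $y$ to $C$, discard those meeting the neighborhood of that pocket or some $S_\tau$ with $\tau\neq\sigma$.
We discard $O(RL^{114})\leq\eps k$ paths, and the rest form a fan inside $K_\sigma$.
\end{proof}

\subsection{Merging Ends}
Let $Q$ be a path from $b$ to $y$ in a chamber $K$ of $C$, with $|Q|\geq\mu/4$.
A vertex $w\in V(C)$ is a \emph{port} of the end $y$ if some path from $b$ to $w$ has all its other vertices in $K$, and at least $|Q|-5\eps\mu$ of them.
The \emph{tip} at $y$ consists of the last $\max\{1,\lfloor4\eps\mu\rfloor\}$ vertices of $Q$.
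At least half of the vertices of the tip are free.
If $x$ is one of them, then Lemma \ref{lem:rot}, applied to the subpath from $b$ to $x$, shows that fewer than $\eps k$ ends of its fan fail to be ports.
So $x$ has a fan inside $K$ to at least $(1-2\eps)k$ ports of $y$.

Call $\Pi\subseteq V(C)$ \emph{sparse} if it is a union of at most $k/L^{24}$ arcs and $|\Pi|\leq\ell/L^{24}$.

\begin{lemma}\label{lem:cluster}
Let $Q_1,\dots,Q_{R_0}$ be paths with at least $\mu/4$ vertices each, lying in pairwise disjoint chambers of $C$.
Designate one or both ends of each $Q_j$, and let $U_j$ be the set of ports of its designated ends.
If $\Pi$ is sparse and $\mu/2\leq\theta\leq2\mu$, then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item For some $i\neq j$, two distinct vertices $w\in U_i$ and $w'\in U_j$ are joined by an arc of length at most $\theta$ that avoids $\Pi$.
\item There is a set $Z\subseteq V(C)$, with pairwise distances greater than $\theta$ along $C$, such that for at least half of the indices $j$, the tip at each designated end of $Q_j$ contains a vertex with a fan inside its chamber to at least $(1-3\eps)k$ vertices of $Z$.
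\end{enumerate}
If $\theta=(1+4\eps)\mu$, then (a) holds.
\end{lemma}

\begin{proof}
Suppose that (a) fails.
Let $\Pi'$ be the set of vertices within distance $\theta$ of $\Pi$ along $C$, and put $U_j'=U_j\setminus\Pi'$.
For $i\neq j$, a vertex of $U'_i$ and a vertex of $U'_j$ are equal or at distance greater than $\theta$.
Hence the set $Z$ of vertices that lie in at least two of the sets $U'_j$ has the required spacing.
Moreover, the sets $\Pi_j$ of vertices within distance $\theta/2$ of $U'_j\setminus Z$ are pairwise disjoint.
For at least half of the indices, $|\Pi_j|\leq2\ell/R_0$.
Such a set $\Pi_j$ is a union of at most $8k/R_0$ arcs, because its components have at least $\mu/4$ vertices each.

Apply Lemma \ref{lem:spread} to a designated tip and the set $\Pi'\cup\Pi_j$, using the fans to ports described above at free vertices and empty fans elsewhere.
The tip has at least $\eps\mu$ vertices, so some free vertex has only $O(k/L^{12})\leq\eps k$ ends in $\Pi'\cup\Pi_j$.
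Its other ends lie in $Z$, which proves (b).
Finally, (b) implies $(1-3\eps)k\leq|Z|\leq\ell/\theta$, which is false for $\theta=(1+4\eps)\mu$.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $P_1,\dots,P_R$ be paths of span at least $(1-\eps)\mu$ in pairwise disjoint chambers of $C$.
\begin{enumerate}[label=(\alph*)]
\item Their average span is at most $(1+15\eps)\mu$.
\item Call an arc \emph{short} for $\{P_i,P_j\}$ if it has length between $1$ and $(1-40\eps)\mu$ and joins a port of an end of $P_i$ to a port of an end of $P_j$.
Then the paths cannot be split into $R/2$ pairs that have pairwise disjoint short arcs.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $F=C\cup P_1\cup\dots\cup P_R$.
A \emph{merge} takes two ends of $F$ that lie on different components, and an arc of length $g\geq1$ between a port of each.
The arc must lie on a third component and avoid all arcs used earlier.
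The merge reroutes the two ends to these ports within their chambers, and deletes the edges and inner vertices of the arc.
It loses at most $g-1+10\eps\mu$ vertices.
After $t\geq1$ merges, $F$ is a linear forest with $R-t$ components, and all its ends lie in the chambers.
Each chamber meets $F$ in a single path, to which the definition of a port is applied.
That path has been rerouted at most twice, so it has at least $\mu/4$ vertices.

For (b), suppose that the pairing exists, and begin with its $R/2$ merges.
In both cases, continue as follows while $F$ has more than $J_0$ path components.
Choose the $R_0$ path components with the fewest vertices on $C$, and designate one end of each.
Their vertices on $C$, together with the arcs used so far, form a set $\Pi$ with at most $2R$ arcs and at most $R_0\ell/J_0+3R\mu$ vertices.
This set is sparse, so Lemma \ref{lem:cluster} provides a merge with $g\leq(1+4\eps)\mu$.

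After $R-J_0$ merges, Corollary \ref{cor:forest} gives
\[
\ell+\sum_j\|P_j\|-\sum g-J_0-10\eps\mu R\leq |V(F)|\leq\ell+9J_0L\mu ,
\]
and hence $\sum_j\|P_j\|\leq\sum g+11\eps\mu R$.
This proves (a).
In (b) we have $\sum g\leq(1-18\eps)\mu R$, so the average span is at most $(1-7\eps)\mu$, a contradiction.
\end{proof}

By Lemmas \ref{lem:chambers} and \ref{lem:merge}(a), fewer than $k/L^{12}$ fragments of each cycle have span greater than $(1+15\eps)\mu$.
Their total span is at most $\lambda k/L^{12}\leq\eps\ell$.
The spans of all $m<k$ fragments sum to $k\mu$, so
\begin{equation}\label{eq:m}
m\geq(1-O(\eps))k ,
\end{equation}
and all but $O(\eps k)$ fragments are \emph{typical}, meaning that their span is within $\eta\mu$ of $\mu$.

\subsection{Closing Linear Forests}
Given $Z\subseteq V(C)$, call the arcs between consecutive vertices of $Z$ \emph{gaps}.

\begin{definition}
A \emph{connector} for $(C,Z)$ is a connected set $K\subseteq V(G-C)$ with a path $Q$ in $K$, its \emph{core}, each of whose ends has a fan inside $K$ to all but at most $50\eps k$ vertices of $Z$.
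Fix an end $b$ of $Q$.
A vertex $u\in Z$ is an \emph{entry} of $K$ if some path from $b$ to $u$ has all its other vertices in $K$, and at least $|Q|-\Delta$ of them.
\end{definition}

By Lemma \ref{lem:rot}, all but $O(\eps k)$ vertices of $Z$ are entries.
A second application, with the entry fixed and $b$ moving, shows that each entry is joined to all but $O(\eps k)$ vertices of $Z$ by ears through $K$ of length at least $\|Q\|-2\Delta$.

\begin{lemma}\label{lem:close}
Let $F$ be a linear forest with $j\leq4$ components that contains at least $k/2$ gaps of length at most $\beta$.
Suppose that its $2j$ ends, with an isolated vertex counted twice, are entries of $2j$ respective connectors.
Suppose also that these connectors are disjoint from each other and from $F$, and have cores of span at least $\alpha+2\Delta$.
Then $F$ has at most $\ell-j(2\alpha-\beta)$ edges.
\end{lemma}

\begin{proof}
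Choose ends $u,v$, on different components if $j\geq2$.
All but $O(\eps k)$ of the given gaps have the property that both their ends are inner vertices of $F$, and each is joined to each of $u,v$, through the respective connector, by an ear of length at least $\alpha$.
Delete the edges and inner vertices of one such gap.
Add an ear from $u$ to one end of the gap and an ear from $v$ to the other.
If the gap was on the component of $u$, attach $u$ to the end of the gap that was farther from $u$, and likewise for $v$.
This gives a linear forest with $j-1$ components if $j\geq2$, and a cycle if $j=1$.
The number of edges grows by at least $2\alpha-\beta$, and after $j$ steps we have a cycle.
\end{proof}

\begin{lemma}\label{lem:hubs}
There are a set $Z_C\subseteq V(C)$, of size at least $(1-3\eps)k$ and with all gaps longer than $(1-40\eps)\mu$, and ten pairwise disjoint connectors for $(C,Z_C)$.
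Each of them has a core of span at least $(1-9\eps)\mu$ contained in a $C'$-fragment, and meets at most $\eps k$ $C'$-fragments.
\end{lemma}

\begin{proof}
At least $\eps\ell/\lambda\geq k/L^{12}$ of the $C'$-fragments have span at least $(1-\eps)\mu$.
Apply Lemma \ref{lem:chambers} to them.
Among the resulting $2R$ fragments, take a maximal collection of disjoint pairs with disjoint short arcs.
By Lemma \ref{lem:merge}(b), it has fewer than $R/2$ pairs.
Apply Lemma \ref{lem:cluster} to $R_0$ of the unpaired fragments, with both ends designated, $\theta=(1-40\eps)\mu$, and $\Pi$ the union of the chosen arcs.
By maximality, alternative (b) holds.
Its set $Z_C$ has size at most $(1+41\eps)k$.
The chambers in that alternative are connectors, with cores running between the two vertices found in the tips.
\end{proof}

Fix these sets, and call the ten connectors the \emph{fixed connectors} of $C$.
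A gap is \emph{good} if it and its two neighboring gaps have length at most $(1+\eta)\mu$, and the ends of all three are entries of all fixed connectors of $C$.
The amounts by which the gap lengths exceed $(1-40\eps)\mu$ sum to at most $43\eps\ell$.
Hence only $O(\eps k)$ gaps are not good, and they have total length $O(\eps\ell)$.
A vertex of $C$ is \emph{good} if it lies on a good gap.
Given an orientation of $C$, let $d(u)>0$ be the distance from $u$ forward to the next vertex of $Z_C$.
If $u$ is good, then $d(u)\leq(1+\eta)\mu$.

\begin{lemma}\label{lem:ear}
Let $E$ be a path between good vertices $u,v$ of $C$ that do not lie on a common gap.
Suppose that $E$ meets at most four fixed connectors of $C$.
Suppose also that the inner vertices of $E$ on $C$ lie in the interiors of at most two good gaps, and that these interiors avoid $u$ and $v$.
Then, for either orientation, $E$ has length at most
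\[
d(u)+d(v)-\mu+11\eta\mu\leq(1+13\eta)\mu .
\]
\end{lemma}

\begin{proof}
Delete from $C$ the edges and inner vertices of those gaps, and of the arcs from $u$ and from $v$ forward to the next vertex of $Z_C$.
Let $r\leq4$ be the number of distinct arcs deleted.
Each of the $r$ remaining paths has exactly one forward end, and $u$ and $v$ are such ends.
So adding $E$ gives a linear forest with $r-1$ components, whose ends are entries of all fixed connectors.
It avoids at least six of these connectors.
Lemma \ref{lem:close}, with $\alpha=(1-\eta)\mu$ and $\beta=(1+\eta)\mu$, bounds the length of $E$ by
\[
d(u)+d(v)+(r-2)(1+\eta)\mu-(r-1)(1-3\eta)\mu . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:align}
All but $O(\eps k)$ $C$-segments are good gaps.
\end{lemma}

\begin{proof}
Almost all $C$-fragments are typical, and the gaps that are not good are few and have small total length.
So all but $O(\eps k)$ vertices of $M$ are good.
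It follows that all but $O(\eps k)$ vertices $u\in M$ have these properties: $u$ is good; both $C'$-fragments at $u$ are typical and avoid the fixed connectors of $C$; and their other anchors $v_1,v_2$ are good and are anchors of typical $C$-fragments only.

Suppose that such a vertex $u$ is not in $Z_C$.
Orient $C$ so that $d(u)\leq(1+\eta)\mu/2$.
The two $C'$-segments at $u$ are ears of length at least $(1-\eta)\mu$.
By Lemma \ref{lem:ear}, both $v_1$ and $v_2$ must lie on the gap containing $u$.
As $C$ is a longest cycle, both are at distance at least $(1-\eta)\mu$ from $u$.
They are therefore within distance $2\eta\mu$ of each other, which contradicts the last property.

Thus $|M\setminus Z_C|=O(\eps k)$.
By \eqref{eq:m} and $|Z_C|\leq(1+41\eps)k$, also $|Z_C\setminus M|=O(\eps k)$.
The lemma follows.
\end{proof}

\subsection{Sealing the Fragments}
Call a fragment \emph{good} if it is typical, it avoids all fixed connectors of $X$ and $Y$, and each segment of either cycle that ends at one of its anchors is a good gap of that cycle.
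All but $O(\eps k)$ fragments are good.
If $\sigma$ is good, then $B_\sigma$ also avoids the fixed connectors, since a connected set that avoids $M$ can leave $B_\sigma$ only through $\sigma$.
Call a good fragment $\sigma$ \emph{sealed} if every path in $B_\sigma$ from an end of $\sigma$ to an exit has span less than $0.51\mu$.

\begin{lemma}\label{lem:sealed}
All but $O(\eps k)$ fragments are sealed.
\end{lemma}

\begin{proof}
For each good unsealed fragment $\sigma$, fix a path in $B_\sigma$ of span at least $0.51\mu$ from an end of $\sigma$ to an exit.
Prepend the anchor $u$ at that end, and append a link to a fragment $\tau$.
Let $C$ be the cycle that does not contain $\tau$.

Suppose first that the link or $\tau$ meets a fixed connector of $C$, or that $\tau$ is good.
In the former case, follow the link and then $\tau$ only as far as the first vertex in such a connector, continue within it to its core, and finish along the longer part of the core.
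Otherwise, finish along the longer part of $\tau$.
We obtain a path $P$ from $u$, with at most $2\lambda+1$ vertices, that meets at most one fixed connector of $C$.
It contains the path chosen in $B_\sigma$, followed by at least $(1-\eta)\mu/2$ vertices outside $C$.

Let $\Pi$ consist of the gaps that are not good and the two gaps at $u$.
By Lemma \ref{lem:spread}, one of the last $\max\{1,\lfloor\eta\mu\rfloor\}$ vertices of $P$ has a fan of at least $k/2$ paths to $C$ with all ends outside $\Pi$.
Shorten $P$ to this vertex.
Stop each path of the fan at its first vertex, if any, in a fixed connector of $C$ not met by $P$.
Now apply Lemma \ref{lem:rot}, which misses at most $\eps\mu$ vertices.
If the resulting path ends in one of these connectors, extend it through that connector to $V(C)\setminus\Pi$.
We obtain a path that satisfies the hypotheses of Lemma \ref{lem:ear} and has length at least
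\[
0.51\mu+(1-\eta)\mu/2-2\eta\mu>(1+13\eta)\mu ,
\]
a contradiction.

So $\tau$ is not good, and both $\tau$ and the link avoid the fixed connectors of $C$.
Suppose that another good unsealed fragment $\sigma'$ leads to the same $\tau$, and that neither anchor of $\sigma'$ lies on a common gap with $u$.
The two links and $\tau$ contain a path from our exit of $\sigma$ to $\sigma'$.
Starting from $u$, follow the chosen path in $B_\sigma$, then this path, and then the longer part of $\sigma'$ to its anchor.
The result has length at least $0.51\mu+(1-\eta)\mu/2$, again contradicting Lemma \ref{lem:ear}.
At most twelve fragments have an anchor on a common gap with $u$.
Hence each of the $O(\eps k)$ possible fragments $\tau$ arises from at most twelve fragments $\sigma$.
\end{proof}

We can now prove the structure theorem.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $\sigma$ be a sealed $C'$-fragment, and take a fan of $k$ paths from an end of $\sigma$ to $V(G)\setminus B_\sigma$.
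If at least $\eps k$ of them ended outside $M$, then Lemma \ref{lem:rot} would give a path in $B_\sigma$ of span at least $\|\sigma\|-\Delta>0.51\mu$ from the other end of $\sigma$ to an exit.
So each end of $\sigma$ has a fan inside $B_\sigma$ to at least $(1-\eps)k$ vertices of $M$.
In particular, $B_\sigma$ is a connector for $(C,M)$ with core $\sigma$.
From now on we use only these connectors, so the gaps are the segments.

Let $a_X$ and $a_Y$ be the second largest spans among the sealed $X$-fragments and the sealed $Y$-fragments, respectively.
Fix two sealed $X$-fragments of span at least $a_X$.
For all but $O(\eps k)$ $Y$-fragments $\tau$, both anchors of $\tau$ are entries of both corresponding connectors.
Apply Lemma \ref{lem:close} to the path obtained from $Y$ by deleting the segment of $\tau$, with $\alpha=a_X-2\Delta$ and $\beta=a_Y$.
This gives $\|\tau\|\geq2a_X-a_Y-4\Delta$.
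Some such $\tau$ has span at most $a_Y$, so $a_X\leq a_Y+2\Delta$.
The same holds with $X$ and $Y$ exchanged.
Consequently, for $a=a_Y\leq(1+\eta)\mu$, the family $\mathcal S$ of sealed fragments with span within $8\Delta$ of $a$ contains all but $O(\eps k)$ fragments.

Call $u\in M$ \emph{flexible} if, for each of the two cycles, $u$ is an entry of $B_\rho$ for at least $k/2$ fragments $\rho\in\mathcal S$ of that cycle.
Each $B_\rho$ has only $O(\eps k)$ non-entries, so by double counting all but $O(\eps k)$ vertices of $M$ are flexible.
Let $M_0$ consist of those $u\in M$ for which all four fragments with anchor $u$ belong to $\mathcal S$ and have flexible anchors.
By \eqref{eq:m}, $|M_0|\geq(1-O(\eps))k$.

Every regular fragment $\sigma$ lies in $\mathcal S$.
The orders of the two subpaths from an exit to the ends of $\sigma$ sum to $\|\sigma\|\geq(1-\eta)\mu$, and each is less than $0.51\mu-1$.
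This proves (i).
For (ii), apply Lemma \ref{lem:rot} to the longer part of $\sigma$ from $z$, using the paths of the above fan that end in $M_0\setminus\{u\}$.

For (iii), orient $C$.
Delete the edges and inner vertices of the $C$-segments whose fragments meet $E$, and of the segments that follow the two ends of $E$.
Say that $r\leq5$ segments are deleted; each has length at most $a+8\Delta$.
As in Lemma \ref{lem:ear}, adding $E$ gives a linear forest with $r-1$ components, and all its ends are flexible.
The interior of $E$ is connected in $G-M$, so it meets at most three sets $B_\rho$ with $\rho$ regular.
We can therefore assign to the ends distinct connectors $B_\rho$ that avoid the forest, with $\rho$ a regular $C'$-fragment.
Lemma \ref{lem:close}, with $\alpha=a-10\Delta$ and $\beta=a+8\Delta$, bounds the length of $E$ by
\[
r(a+8\Delta)-(r-1)(a-28\Delta)\leq a+152\Delta . \qedhere
\]
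\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}
The hypothesis implies $k\geq L^A$ and $\mu\leq k/L^{2A}$, and hence $\Delta=0$.
We show that our standing assumptions are contradictory whenever $\Delta=0$.

By Theorem \ref{thm:structure}, every regular fragment has span exactly $a$, and only $O(\eps k)$ fragments are irregular.
Since $G-M$ is connected, each regular fragment has a link.
Either one of these links ends on a regular fragment, or two of them, from different regular fragments, end on the same irregular fragment.
In both cases there is a path $P$ in $G-M$ between distinct regular fragments $\sigma$ and $\sigma'$ whose interior avoids $B_\sigma$ and $B_{\sigma'}$, all regular fragments, and one of the two cycles.
Call that cycle $C$.

Extend $P$ along the longer part of $\sigma$ to an anchor $u$.
Extend its other end through $B_{\sigma'}$ to $M_0\setminus\{u\}$, using Theorem \ref{thm:structure}(ii).
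The resulting path has at least $a/2$ vertices in each of $B_\sigma$ and $B_{\sigma'}$, so its length is at least $a+1$.
This contradicts Theorem \ref{thm:structure}(iii). \qed

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that $m\leq k-3$, so that $G-M$ is $3$-connected.
By the preceding proof we may assume that $\Delta\geq1$, and hence that $\mu$ is large.

We first show that $G[B_\sigma]$ contains a cycle $O_\sigma$ of length at least $0.06\mu$ for every regular fragment $\sigma$.
Let $\sigma^\circ$ be the smallest subpath of $\sigma$ containing all its exits.
By Theorem \ref{thm:structure}(i), some component $D$ of $G[B_\sigma]-\sigma^\circ$ contains a path with at least $0.489\mu$ vertices.
All neighbors of $D$ in $G-M$ lie on $\sigma^\circ$.
Add to $D$ a new triangle, and join each of its vertices to every vertex of $D$ that has a neighbor on $\sigma^\circ$.
This graph is $3$-connected, since after the deletion of any two vertices, each remaining vertex of $D$ can still reach the triangle.
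By Theorem \ref{thm:BL}, it has a cycle of length at least $0.19\mu$.
If this cycle lies in $D$, take it as $O_\sigma$.
Otherwise, deleting the triangle leaves at most three subpaths of the cycle, and the longest has at least $0.06\mu$ vertices.
Both its ends have neighbors on $\sigma^\circ$, so we can close it along $\sigma^\circ$.

Let $T_\sigma$ be the union of the regular fragments other than $\sigma$.
For $C\in\{X,Y\}$, let $G_C$ be obtained from $G-M$ by deleting the irregular $C$-fragments.
Suppose that $G_C$ contains two disjoint paths from $O_\sigma$ to $T_\sigma$, which we may take to be minimal.
They end at exits of regular fragments.
Join them by the longer arc of $O_\sigma$, and extend them along those fragments to two distinct anchors, going in opposite directions if the two fragments coincide.
By Theorem \ref{thm:structure}(i), the resulting path has length at least
\[
2\cdot0.489\mu+0.03\mu=1.008\mu>a+152\Delta ,
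\]
contrary to Theorem \ref{thm:structure}(iii).
So by Menger's theorem, a single vertex $s_C(\sigma)$ meets every path from $O_\sigma$ to $T_\sigma$ in $G_C$.

Since $G-M$ is $3$-connected, it contains a minimal path from $O_\sigma$ to $T_\sigma$ that avoids both $s_X(\sigma)$ and $s_Y(\sigma)$.
This path must meet an irregular fragment.
Let $\rho$ be the first one it meets, and let $C$ be the cycle that does not contain $\rho$.
Continuing along $\rho$ in a direction that avoids $s_C(\sigma)$, we reach an end $x$ of $\rho$ by a path from $O_\sigma$ in $G_C-s_C(\sigma)$.
Therefore $s_C(\sigma)$ meets every path from $x$ to $T_\sigma$ in $G_C$.
Since our path leaves $B_\sigma$, it also contains a path $P_\sigma$ from $x$ to $\sigma$ in $G_C-s_C(\sigma)$.

There are at least $k$ regular fragments in total and only $O(\eps k)$ possible vertices $x$.
So three regular fragments $\sigma_1,\sigma_2,\sigma_3$ give the same $x$, and hence the same $C$.
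Write $s_i=s_C(\sigma_i)$ and $P_i=P_{\sigma_i}$.
Then $s_i\notin V(P_i)$, while $s_i\in V(P_j)$ for $j\neq i$.
Thus $s_1$ and $s_2$ are distinct vertices of $P_3$, and we may assume that $s_1$ is nearer to $x$.
Follow $P_1$ from $x$ to $s_2$, and then follow $P_3$ from $s_2$ to $\sigma_3$.
This is a walk from $x$ to $T_{\sigma_1}$ in $G_C$ that avoids $s_1$, a contradiction.
Hence $m\geq k-2$. \qed

\end{document}
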